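# Global existence for multiphase mean curvature flow with arbitrary surface tensions and mobilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of Mullins' grain growth model with independently prescribed surface tensions and mobilities. The dimension, the number of phases and the initial finite-perimeter partition of the torus are arbitrary. No convergence of energies is assumed. The solution satisfies a Brakke inequality, transports the phases, and has a density that is a sum of surface tensions. For almost every choice of tensions and every choice of mobilities, an exact motion law holds even where interfaces have merged. The proof builds on the weak coupling of scalar Allen–Cahn equations introduced by Laux and Takasao.

## 1. Introduction

Let $N\ge2$ phases partition $\mathbb T=\mathbb R^d/\mathbb Z^d$, $d\ge2$. The interface between phases $i\ne j$ has a surface tension $\sigma_{ij}=\sigma_{ji}>0$ and a mobility $\mu_{ij}=\mu_{ji}>0$. The grain growth model [Mu] is

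$$V_{ij}=\mu_{ij}\sigma_{ij}H_{ij}\ \text{ on interfaces},\qquad \sigma_{ij}\nu_{ij}+\sigma_{jk}\nu_{jk}+\sigma_{ki}\nu_{ki}=0\ \text{ at triple junctions}.\tag{1}$$

Our only standing assumption is the usual strict triangle inequality $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ for distinct $i,j,k$.

### Previous results

- Classical planar solutions exist for a short time [BR].
- For **equal tensions and equal mobilities**, Kim–Tonegawa [KT] and Stuvard–Tonegawa [ST], building on Brakke [Br], constructed global integral Brakke flows that transport the phases. Schulze–White [SW] used elliptic regularization with unit weights. Laux–Takasao [LT] obtained rectifiable Brakke flows as unconditional limits of an Allen–Cahn system.
- For **unequal tensions**, the global results of Laux–Otto [LO] and Laux–Simon [LS] assume that the approximate energies converge to the energy of the limit. So does the result of Laux–Lelmi [LL], which allows a general class of tensions and mobilities.
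- The convergence theorem of [FM] holds while a strong solution exists, and the analysis of general mobilities in [BBM] is formal. Dai, Fu, Wang and Wang [DFWW] treat general planar Allen–Cahn systems unconditionally. Their limit may carry a tangential defect, and its energy flux is not identified with the velocity of the phases.

To my knowledge, no unconditional global existence theorem was available for general $\sigma$ and $\mu$. One expects weighted elliptic regularization to cover the special case $\mu_{ij}=1/\sigma_{ij}$. In the general case Huisken's monotonicity formula is not available.

### Weak solutions

Put $m_{ij}=\mu_{ij}\sigma_{ij}$, with minimum $m_-$ and maximum $m_+$. A *partition* is a map $\chi\in BV(\mathbb T;\{\mathbf e_1,\dots,\mathbf e_N\})$. Set

$$\Sigma_{ij}=\partial^*\{\chi_i=1\}\cap\partial^*\{\chi_j=1\},\quad s_{ij}=\sigma_{ij}\mathcal H^{d-1}\llcorner\Sigma_{ij},\quad s=\sum_{i<j}s_{ij},\quad E(\chi)=s(\mathbb T).$$

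Convergence of measures is weak-$*$. A measurable family of measures $(\omega_t)$ is identified with $\omega=\omega_t\,dt$.

**Definition.** A *weak solution* starting from a partition $\chi^0$ consists of partitions $\chi(t)$, finite measures $\omega_t$, vector fields $U,H\in L^2(\omega)$, a function $D\in L^1(\omega)$, and Borel functions $\overline m,\underline m$ with values in $[m_-,m_+]$, such that:

- **(W1)** $\chi\in C([0,\infty);L^1)$, $\chi(0)=\chi^0$, $\omega_0=s(0)$, and $\omega_t\ge s(t)$ for all $t$.
- **(W2)** For a.e. $t$, $\omega_t=\theta\,\mathcal H^{d-1}\llcorner\Gamma_t$ is rectifiable with unit normal $\nu$, the fields $U,H$ are parallel to $\nu$, and $\operatorname{div}((\mathrm{Id}-\nu\otimes\nu)\omega_t)=H\omega_t$.
- **(W3)** $\partial_t\chi_i+U\cdot\nabla\chi_i=0$ for every $i$.
- **(W4)** For all $0\le t_1<t_2$ and all nonnegative $\varphi\in C^1$,
$$\int\varphi\,d\omega_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int(\partial_t\varphi+U\cdot\nabla\varphi-D\varphi)\,d\omega_t\,dt .$$
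- **(W5)** $\omega$-a.e., for all $p,q\in\mathbb R^d$,
$$2p\cdot U+2q\cdot H\le D+\overline m|p|^2+2p\cdot q+|q|^2/\underline m .$$
- **(W6)** With $\Delta_{ij}=|\overline m-m_{ij}|+|1/\underline m-1/m_{ij}|$, there is $C_*$ such that $\Delta_{ij}\,\omega_t\le C_*(\omega_t-s_{ij}(t))$ for a.e. $t$ and all $i\ne j$.

Condition (W2) contains the junction condition in (1). Condition (W5) is what survives of the identities $U=mH$, $D=m|H|^2$ when sheets with different $m$ are averaged. Taking $p=0$, $q=0$ and $q=-m_{ij}p$ in it gives, respectively,

$$\underline m|H|^2\le D,\qquad |U|^2\le\overline mD,\qquad |U-m_{ij}H|^2\le CD\,\Delta_{ij}.\tag{2}$$

Hence **$U=\mu_{ij}\sigma_{ij}H$ a.e. on the part of $\Sigma_{ij}$ where $\theta=\sigma_{ij}$**, that is, wherever the interface is a single sheet.

A *walk* from $k_0$ to $k_\ell$ is a sequence of phases $k_0,\dots,k_\ell$ with $k_{l-1}\ne k_l$. Its *tension* is $\sum_l\sigma_{k_{l-1}k_l}$ and its *drag* is $\sum_l1/\mu_{k_{l-1}k_l}$. Call $(\sigma,\mu)$ *nonresonant* if, for integers $n_{ij}$,

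$$\sum_{i<j} n_{ij}\sigma_{ij}=0\quad\Longrightarrow\quad\sum_{i<j} n_{ij}/\mu_{ij}=0 .$$

This holds for every $\mu$ if the tensions are rationally independent. It also holds for every $\sigma$ if $\mu_{ij}=c/\sigma_{ij}$.

**Theorem A.** For all $d,N,\sigma,\mu$ and every partition $\chi^0$ there is a weak solution with the following properties, for a.e. $t$ and $\omega_t$-a.e. $x$.

1. The density $\theta(x,t)$ is the tension of a walk joining the two, possibly equal, phases on the two sides of $\Gamma_t$ at $x$.
2. If $(\sigma,\mu)$ is nonresonant, then along this walk
$$\Big(\sum_l\frac1{\mu_{k_{l-1}k_l}}\Big)U=\Big(\sum_l\sigma_{k_{l-1}k_l}\Big)H ,$$
and Brakke's inequality (W4) holds with $D=U\cdot H$.

In the nonresonant case the auxiliary functions $D,\overline m,\underline m$ can therefore be discarded. For $\sigma\equiv\mu\equiv1$ one recovers an integral Brakke flow transporting the phases, as in [ST].

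### The approximating system

Let $W(u)=18u^2(1-u)^2$ and $\Phi(u)=3u^2-2u^3$, so that $\Phi'=\sqrt{2W}$ on $[0,1]$. Put $g(u)=1-\sum_i\Phi(u_i)$. Let $\Pi\ge0$ be smooth and convex with zero set $[0,1]$.

For the unordered pairs $ij$, choose disjoint closed intervals $I_{ij}\subset(0,1)$. Choose smooth $\phi_{ij}:\mathbb R\to[0,1]$ supported in $I_{ij}$ and equal to $1$ at a point $z_{ij}$. With $S=2\max\sigma_{ij}$, set $a_i=S-\sum_{j\ne i}(S-\sigma_{ij}/2)\phi_{ij}$. Then

$$a_i+a_j\ge\sigma_{ij}\ \text{ with equality at }z_{ij},\qquad a_i+a_j\ge2\sigma_{ij}\ \text{ outside }I_{ij}.\tag{3}$$

Let $m:\mathbb R\to[m_-,m_+]$ be smooth, equal to $m_{ij}$ on $I_{ij}$, and constant outside $[0,1]$. For small $\varepsilon>0$ put

$$M=\lfloor\tfrac18\log_2(1/\varepsilon)\rfloor,\qquad\delta_k=2^{-M-k}\ge\varepsilon^{1/4}\quad(1\le k\le M).$$

The unknowns are phase fields $u_1,\dots,u_N$ and *label fields* $v_1,\dots,v_M$, with mean $\bar v=\frac1M\sum_kv_k$. The energy is $E_\varepsilon=\int e\,dx$, where

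$$e=\sum_ie_i+\frac{g(u)^2}{2\sqrt\varepsilon}+e_{\rm lab},\qquad e_i=\frac\varepsilon2|\nabla u_i|^2+\frac{a_i(\bar v)^2}{\varepsilon}W(u_i),$$

$$e_{\rm lab}=\frac1M\sum_k\delta_k\Big(\frac12|\nabla v_k|^2+\frac{\Pi(v_k)}{\varepsilon^2}\Big).$$

We study the gradient flow

$$\begin{aligned}\varepsilon\,\partial_tu_i&=m(\bar v)\big[\varepsilon\Delta u_i-\varepsilon^{-1}a_i(\bar v)^2W'(u_i)+\varepsilon^{-1/2}g(u)\Phi'(u_i)\big],\\ \delta_k\big(\partial_tv_k-\Delta v_k+\varepsilon^{-2}\Pi'(v_k)\big)&=-f,\qquad f=\varepsilon^{-1}\textstyle\sum_i(a_i^2)'(\bar v)\,W(u_i).\end{aligned}\tag{4}$$

**Theorem B.** Every partition $\chi^0$ admits smooth initial data, with all components in $[0,1]$, such that $u^\varepsilon(0)\to\chi^0$ in $L^1$ and $E_\varepsilon\to E(\chi^0)$. For any such data, every sequence $\varepsilon\to0$ has a subsequence along which $u^\varepsilon(t)\to\chi(t)$ in $L^1$ and $e(\cdot,t)\,dx\to\omega_t$ for all $t\ge0$. The limit is a weak solution, with $C_*$ depending only on $\sigma$ and $\mu$.

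**Limitations.** As in the equal-tension theory, multiple sheets are not excluded. For resonant parameters, which form a null set, the law on multiple sheets is only (W5)–(W6). Theorem A uses a further limit of solutions from Theorem B. Uniqueness is not addressed.

### Method

The key idea comes from [LT]: couple scalar equations through the nonnegative, lower-order penalty $g^2/\sqrt\varepsilon$, so that scalar discrepancy estimates apply to each component. With constant weights $a_i$, this gives only tensions of the form $a_i+a_j$.

We let a slowly varying label $\bar v$ select the tension and the mobility. The label could create a stress of its own. Spreading it over $M$ scales makes its energy $O(1/|\log\varepsilon|)$ (Lemma 2). This rate is just enough for an elliptic monotonicity formula on time slices, in the spirit of [RS], which replaces Huisken's formula.

For Theorem A we use Ilmanen's restarting device [Il] (see also [ADMS]). A space-time Lipschitz approximation then identifies the velocity of merged sheets.

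We use standard facts on BV functions and differentiation of measures [AFP], and two further theorems.

- **Allard** [Al1, 5.5]: a varifold with locally bounded first variation, whose weight has positive upper density almost everywhere, is rectifiable.
- **Preiss** [Pr, 2.5]: a Radon measure has a nonzero tangent measure at almost every point.

## 2. Estimates for the phase fields

In this section the initial data are smooth, take values in $[0,1]$, and have bounded energy. Constants do not depend on $\varepsilon$, which is small.

**Lemma 1.** System (4) has a global smooth solution, with $0\le u_i\le1$ and $-1\le v_k\le2$. In the variables $x/\varepsilon$ and $\tau=t/\varepsilon^2$, the derivatives of $u_i,v_k$ of each order are uniformly bounded for $\tau\ge1$. In these variables,

$$|\nabla\bar v|+|\nabla^2\bar v|+|\partial_\tau\bar v|\le C\varepsilon^{3/16}\qquad\text{for }\tau\ge\varepsilon^{-3/4}.$$

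*Proof.* Local existence is standard. The maximum principle gives $0\le u_i\le1$, so $|f|/\delta_k\le C_1\varepsilon^{-5/4}$. The endpoints of the interval $\{|\Pi'|\le C_1\varepsilon^{3/4}\}\subset[-1,2]$ are therefore barriers for $v_k$. In the rescaled variables this gives $|(\partial_\tau-\Delta)v_k|\le C\varepsilon^{3/4}$.

Interior $L^p$ estimates give Hölder bounds for $v_k$, hence for $m(\bar v)$, and then for $u_i$. Schauder estimates give all higher bounds and global existence. The constants do not depend on $M$, since the labels interact only through their mean.

Duhamel's formula over a time $R=\varepsilon^{-3/4}$ gives $|\nabla\bar v|\le C(R^{-1/2}+\varepsilon^{3/4}R^{1/2})\le C\varepsilon^{3/8}$. Interpolation with $|\nabla^3\bar v|\le C$ bounds $\nabla^2\bar v$. The equation then bounds $\partial_\tau\bar v$. ∎

Let $y$ range over all the fields. Put $(c_y,m_y)=(\varepsilon,m(\bar v))$ for $y=u_i$, and $(c_y,m_y)=(\delta_k/M,1)$ for $y=v_k$. Then (4) reads $c_y\partial_ty=-m_y\,\delta E_\varepsilon/\delta y$. Define $Q,U,H,D$ by

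$$\begin{aligned}Qe&=\sum c_y\nabla y\otimes\nabla y,& Ue&=-\sum c_y\,\partial_ty\,\nabla y,\\ He&=-\sum\frac{c_y}{m_y}\partial_ty\,\nabla y,& De&=\sum\frac{c_y}{m_y}(\partial_ty)^2,\end{aligned}$$

setting them to zero where $e=0$. Direct differentiation gives

$$\partial_te+\operatorname{div}(Ue)=-\sum\frac{c_y}{m_y}(\partial_ty)^2\le-De,\qquad\operatorname{div}((\mathrm{Id}-Q)e)=He.\tag{5}$$

So the energy decreases, and $\mathbf D(t)=\int\sum c_ym_y^{-1}(\partial_ty)^2dx$ satisfies $\int_0^\infty\mathbf D\,dt\le C$.

**Lemma 2.** For $t>0$, $\displaystyle\int e_{\rm lab}\,dx\le\frac CM\big(1+\mathbf D(t)^{1/2}\big)$.

*Proof.* Put $v_0=0$ and $R_k=\int\frac12|\nabla v_k|^2+\varepsilon^{-2}\Pi(v_k)$. By convexity and (4),

$$\delta_k(R_k-R_{k-1})\le-\int(f+\delta_k\partial_tv_k)(v_k-v_{k-1}).$$

Sum over $k$. Since $\delta_{k+1}=\delta_k/2$, the left side is at least $\frac12\sum\delta_kR_k$. Since $f$ does not depend on $k$, its contribution telescopes to $-\int fv_M\le C$. The remaining terms are at most

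$$3\sum\delta_k\|\partial_tv_k\|_{L^2}\le3\Big(\sum\delta_k\Big)^{1/2}(M\mathbf D)^{1/2}\le3\mathbf D^{1/2}.\qquad∎$$

Let $\xi_i=\frac\varepsilon2|\nabla u_i|^2-\varepsilon^{-1}a_i(\bar v)^2W(u_i)$ be the discrepancy of $u_i$. The next proof adapts scalar arguments from [Ch, HT, LT].

**Lemma 3.** For $t\ge\varepsilon$ and $0<\lambda\le\frac14$,

$$\int_{\{u_i\notin[\lambda,1-\lambda]\}}e_i\le C\big(\lambda+\varepsilon^{1/2}+\varepsilon\mathbf D^{1/2}\big),\qquad\int(\xi_i)_+\le C\varepsilon^{1/48}\big(1+\mathbf D^{1/2}\big).$$

*Proof.* Write $u=u_i$ and $A=a_i(\bar v)^2$.

*First estimate.* Let $h(u)$ be continuous, equal to $u$ on $[0,\lambda]$, equal to $u-1$ on $[1-\lambda,1]$, and affine in between. Then $hW'\ge0$ and $|h|\le\sqrt W$. On the outer intervals $h'=1$ and $hW'\ge W$. On the middle interval $|h'|\le4\lambda$. Divide the equation by $m$ and test it with $h(u)$. Since $\int W\le C\varepsilon$,

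$$\int\varepsilon h'|\nabla u|^2+\varepsilon^{-1}AW'h\le C\varepsilon^{-1/2}\!\int W+C\varepsilon\!\int|\partial_tu|\sqrt W\le C\varepsilon^{1/2}+C\varepsilon\mathbf D^{1/2}.$$

The middle interval contributes at least $-C\lambda$ to the left side, and the estimate follows.

*A pointwise bound.* Use the rescaled variables, with $\tau\ge\varepsilon^{-3/4}$. Put

$$\eta=\varepsilon^{1/16},\qquad\mathcal L=m^{-1}\partial_\tau-\Delta,\qquad P=\tfrac12|\nabla u|^2-AW(u)-\eta u(1-u).$$

By Lemma 1, $\mathcal Lu=-AW'+O(\eta^3)$ and $\mathcal L\nabla u=-AW''\nabla u+O(\eta^3)$. With $Y=AW'+\eta(1-2u)$ we obtain

$$\mathcal LP=-|\nabla^2u|^2+YAW'-2\eta|\nabla u|^2+O(\eta^3).$$

Since $W'$ and $1-2u$ have the same sign, $YAW'\le Y^2$.

Consider a spatial maximum of $P$ at which $P\ge\eta$. There $|\nabla u|^2\ge2P\ge2\eta$ and $\nabla^2u\,\nabla u=Y\nabla u+O(\eta^3)$. Hence $|\nabla^2u|^2\ge Y^2-C\eta^{5/2}$, and

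$$m^{-1}\partial_\tau P\le\mathcal LP\le-4\eta P+C\eta^{5/2}\le-3\eta P .$$

It follows that $\max P\le\max\{\eta,\,C\exp(-3m_-\eta(\tau-\varepsilon^{-3/4}))\}$, which equals $\eta$ for $\tau\ge1/\varepsilon$. In the original variables, $\xi_i\le2\eta/\varepsilon$ for $t\ge\varepsilon$.

*Second estimate.* The set $\{u\in[\lambda,1-\lambda]\}$ has volume at most $C\varepsilon/\lambda^2$, so it contributes at most $C\eta/\lambda^2$ to $\int(\xi_i)_+$. On its complement use $\xi_i\le e_i$ and the first estimate. Take $\lambda=\varepsilon^{1/48}$. ∎

Define $\kappa\in[0,2]$ by $\kappa e=\sum_i(\xi_i)_++2e_{\rm lab}$. Since $\varepsilon|\nabla u_i|^2=e_i+\xi_i$, Lemmas 2 and 3 give

$$\operatorname{tr}Q\le1+\kappa,\qquad\int\kappa e\,dx\le\frac{C(1+\mathbf D(t)^{1/2})}{|\log\varepsilon|}\quad(t\ge\varepsilon).\tag{6}$$

Applying Young's inequality to $-2\sum c_y\,\partial_ty\,\nabla y\cdot(p+q/m_y)$ gives, with $m=m(\bar v)$,

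$$2p\cdot U+2q\cdot H\le D+m|p+q/m|^2+C\kappa(|p|^2+|q|^2),\tag{7}$$

$$2p\cdot U\le D+C\,Qp\cdot p,\qquad2p\cdot H\le D+C\,Qp\cdot p.\tag{8}$$

Finally, $w_i=\Phi(u_i)$ satisfies

$$a_i(\bar v)|\nabla w_i|\le e_i,\qquad|\partial_tw_i|\le C\sqrt D\,e.\tag{9}$$

## 3. The surface tensions of the limit

Fix a pair $ij$. Call positive symmetric weights $\tilde\sigma_{kl}$ *admissible* if every walk from $i$ to $j$ has total weight at least $\sigma_{ij}$. The weights $\sigma$ are admissible. For a small $c_0=c_0(\sigma)\in(0,\frac12]$, so are

$$\tilde\sigma_{ij}=\sigma_{ij},\qquad\tilde\sigma_{kl}=(1-c_0)\sigma_{kl}\ \text{ for all other pairs}.\tag{10}$$

Indeed, a walk without the step $ij$ visits a third phase $k$. Its tension is then at least $\sigma_{ik}+\sigma_{kj}>\sigma_{ij}$.

**Lemma 4.** Let $\tilde\sigma$ be admissible and let $\chi$ be a partition. Every weak limit of either of the following sequences dominates the measure $s_{ij}$ of $\chi$.

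(a) $\psi(\bar v^\varepsilon)e\,dx$, where the fields are smooth with bounded energy, $u^\varepsilon\in[0,1]^N$, $u^\varepsilon\to\chi$ in $L^1$, and $\psi:\mathbb R\to[\frac12,1]$ is Lipschitz with $\psi\,(a_k+a_l)\ge\tilde\sigma_{kl}$ for all $k\ne l$.

(b) $\sum_{k<l}\tilde\sigma_{kl}\mathcal H^{d-1}\llcorner\Sigma^n_{kl}$, where $\chi^n\to\chi$ in $L^1$ are partitions with bounded energy.

*Proof.* (a) We may assume convergence a.e. Let $J$ be a segment containing points at which $u^\varepsilon$ tends to $\mathbf e_i$ and to $\mathbf e_j$. We claim that $\liminf\int_J\psi e\ge\sigma_{ij}$. We may assume $\int_Je\le C$.

For small $\lambda$ let $O_k=\{w:|w-\mathbf e_k|_\infty\le\lambda\}$. By continuity, there are a walk from $i$ to $j$ and disjoint open intervals $J_l\subset J$ such that, on $J_l$, the map $w$ passes from $O_{k_{l-1}}$ to $O_{k_l}$ while avoiding $\bigcup_kO_k$.

On $J_l$ we have $e\ge c_\lambda\varepsilon^{-1/2}$, so $|J_l|\le C_\lambda\varepsilon^{1/2}$. Also $|\nabla\bar v|^2\le2\varepsilon^{-1/4}e$. Hence $\bar v$ oscillates by at most $C_\lambda\varepsilon^{1/8}$ on $J_l$. Both $w_{k_{l-1}}$ and $w_{k_l}$ change by at least $1-2\lambda$ there. By (9),

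$$\int_{J_l}\psi e\ge(1-2\lambda-o(1))\,\tilde\sigma_{k_{l-1}k_l},$$

uniformly in $l$. Summing and letting $\lambda\to0$ proves the claim.

Now let $x\in\Sigma_{ij}$, and slice $B_\rho(x)$ by chords parallel to the normal at $x$. As $\rho\to0$, the proportion of chords meeting both phases in positive length tends to one. By Fatou's lemma, the limit measure has lower $(d-1)$-density at least $\sigma_{ij}$ at $x$. The density theorem [AFP, Theorem 2.56] gives the assertion.

(b) On almost every segment, the jumps of $\chi^n$ form a walk. So the one-dimensional claim is immediate, and the same slicing applies. ∎

**Lemma 5.** Initial data as in Theorem B exist.

*Proof.* Let $v^0:\mathbb T\to[0,1]$ be smooth and set every $v_k=v^0$. Then $\int e_{\rm lab}\to0$.

Let $h=\varepsilon^{3/4}$, and let $K_h$ be the probability kernel proportional to $\exp(-\sqrt{1+|x/h|^2})$. Fix $i$ and put

$$a=a_i(v^0),\qquad\phi=K_h*\chi_i^0,\qquad\lambda=K_h*|\nabla\chi^0_i|+h .$$

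Then $|\nabla\phi|\le\lambda$ and $|\nabla\lambda|\le\lambda/h$. The profile $q(z)=(1+e^{-6z})^{-1}$ satisfies $q'^2=2W(q)$ and $\int q'^2=1$. For $r\in(0,1)$ define

$$u^r=q(z),\qquad z=\frac{a(\phi-r)}{\varepsilon\lambda}.$$

We have $|\nabla z|\le\frac a\varepsilon(1+C|z|\varepsilon/h)$. Changing variables from $r$ to $z$ at each point gives

$$\int_0^1e_i(u^r)\,dr\le a\lambda\int_{\mathbb R}q'(z)^2(1+C|z|\varepsilon/h)^2dz=(1+o(1))\,a\lambda .$$

The same substitution gives

$$\int_0^1\|u^r-\chi_i^0\|_{L^1}dr\le C\varepsilon+\|\phi-\chi^0_i\|_{L^1}\le Ch .$$

Also $g^2\le C_2\sum_i|u_i-\chi_i^0|$. Choose $u_i=u^r$ such that $\int e_i+C_2\varepsilon^{-1/2}\|u_i-\chi^0_i\|_{L^1}$ is at most its mean over $r$. Then $u\to\chi^0$, and since $h/\sqrt\varepsilon\to0$,

$$\limsup E_\varepsilon\le\sum_{i<j}\int_{\Sigma_{ij}}(a_i+a_j)(v^0)\,d\mathcal H^{d-1}.$$

Let $v^0$ approximate, in $L^1(s)$, the function equal to $z_{ij}$ on $\Sigma_{ij}$. By (3) and a diagonal argument, $\limsup E_\varepsilon\le E(\chi^0)$. Lemma 4 with $\psi=1$ gives the reverse inequality. ∎

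## 4. Compactness

Fix a smooth nonincreasing function $\gamma$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Suppose that a measure $\omega$ on $\mathbb T$ and a field of symmetric matrices $Q\ge0$ satisfy

$$\operatorname{div}((\mathrm{Id}-Q)\omega)=H\omega.\tag{11}$$

For $x\in\mathbb T$ and $\rho<\frac14$, put $\gamma_\rho(y)=\gamma(|y-x|/\rho)$ and $\Theta(\rho)=\rho^{1-d}\int\gamma_\rho\,d\omega$. Test (11) with $\gamma_\rho(y)(y-x)$ and use $-\gamma'Q\ge0$. This gives

$$\Theta'(\rho)\ge\rho^{1-d}\int\gamma_\rho\Big(\frac{1-\operatorname{tr}Q}{\rho}-2|H|\Big)d\omega.\tag{12}$$

We say that $\omega$ has *positive density* if $\liminf_{\rho\to0}\rho^{1-d}\omega(B_\rho(x))>0$ for $\omega$-a.e. $x$.

**Lemma 6.** Let $(\omega^n,Q^n,H^n)$ satisfy (11), with $\omega^n\to\omega$. Let $\varepsilon_n\to0$ and assume

$$\int G_n\,d\omega^n\le C,\qquad G_n=|H^n|+|\log\varepsilon_n|\,(\operatorname{tr}Q^n-1)_+ .$$

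If $\operatorname{tr}Q^n\le1$, we allow $\varepsilon_n=0$ and omit the second term. Assume that for each $\lambda>0$ there are $c>0$, $R_n\to0$ and Borel sets $Z_n$ such that:

- $\limsup\omega^n(\mathbb T\setminus Z_n)\le\lambda$;
- every $x\in Z_n$ has a positive radius $\rho\in[\varepsilon_n,R_n]$ with $\omega^n(B_\rho(x))\ge c\rho^{d-1}$.

Then $\omega$ has positive density.

*Proof.* Let $Z_n'$ consist of the $x\in Z_n$ such that $\int_BG_n\,d\omega^n\le L\,\omega^n(B)$ for all balls $B$ centred at $x$ of radius less than $\frac12$. By Besicovitch's covering theorem, $\omega^n(Z_n\setminus Z_n')\le C/L$.

At $x\in Z_n'$, (12) and the layer-cake formula give

$$(\log\Theta)'(\rho)\ge-2L-\frac{L}{\rho\,|\log\varepsilon_n|}.$$

The right side has integral at least $-2L$ over $[\varepsilon_n,\frac14]$. Hence $\omega^n(B_{2R}(x))\ge ce^{-2L}R^{d-1}$ for $R_n\le R<\frac14$.

Let $\omega'$ be a weak limit of $\omega^n\llcorner Z_n'$. The lower density of $\omega$ is positive at every point of $\operatorname{spt}\omega'$. Moreover $\omega(\mathbb T\setminus\operatorname{spt}\omega')\le\lambda+C/L$. Let $L\to\infty$ and $\lambda\to0$. ∎

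**Proposition 7.** Let $w^n\in C([0,\infty);L^1(\mathbb T;[0,1]^N))$, and let $\omega^n_t$ be measures with $\omega^n_0(\mathbb T)\le C$. Let $Q^n\ge0$, $U^n$, $H^n$, $D^n$, $\kappa^n\in[0,2]$ and $\overline m^n,\underline m^n\in[m_-,m_+]$ be Borel. Assume, with uniform constants:

- (W4), (8), and (11) for a.e. $t$;
- (W5) up to an error $C\kappa^n(|p|^2+|q|^2)$;
- $\operatorname{tr}Q^n\le1+\kappa^n$ and $\kappa^n\omega^n\to0$;
- $|\nabla w^n(t)|\le C\omega^n_t$ for all $t$, and $|\partial_tw^n|\le C\sqrt{D^n}\,\omega^n$.

Then, along a subsequence, $w^n\to\chi$ in $C_{\rm loc}([0,\infty);L^1)$, $\omega^n_t\to\omega_t$ for every $t$, and

$$(Q^n,U^n,H^n,\overline m^n,1/\underline m^n)\,\omega^n\to(Q,U,H,\overline m,1/\underline m)\,\omega .$$

The limit satisfies (W4) and (W5) for some $D\in L^1(\omega)$. If each $\chi(t)$ is a partition and a.e. $\omega_t$ has positive density, then $Q=\nu\otimes\nu$, and (W2) and (W3) hold.

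*Proof.* *Convergence.* By (W4), the masses $\omega^n_t(\mathbb T)$ and the integrals $\int D^nd\omega^n$ are bounded. By (8), $|U^n|^2+|H^n|^2\le CD^n$. So $w^n(t)$ is bounded in $BV$ and uniformly $\frac12$-Hölder in $t$ with values in $L^1$. The Arzelà–Ascoli theorem applies.

For nonnegative $\varphi\in C^1(\mathbb T)$, (W4) bounds the variation of $t\mapsto\int\varphi\,d\omega^n_t$ on bounded intervals. Helly's theorem gives convergence of $\omega^n_t$ for every $t$.

By the $L^2$ bounds, the limits of $U^n\omega^n$, $H^n\omega^n$ and $\partial_tw^n$ are absolutely continuous with respect to $\omega$, and these sequences do not concentrate in time. Let $D\omega$ be the absolutely continuous part of $\lim D^n\omega^n$. Then (W4) passes to the limit. For fixed $p,q$, (W5) and (8) are linear inequalities between measures. They pass to the limit, and then to absolutely continuous parts. Equation (11) holds for a.e. $t$, and $\operatorname{tr}Q\le1$.

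*Proof of (W2)* (compare [AS]). Fix a typical $t$. Let $x$ be a point of positive lower density that is a Lebesgue point of $\operatorname{tr}Q$ and $|H|$. If $\operatorname{tr}Q(x)<1$, then (12) gives $(\log\Theta)'\ge c/\rho$ for small $\rho$. This forces $\Theta(0+)=0$, a contradiction. So $\operatorname{tr}Q=1$ a.e.

Diagonalize $Q=\sum_l\lambda_l\,\nu_l\otimes\nu_l$. By (11), the varifold $\omega_t\otimes\sum_l\lambda_l\delta_{\nu_l^\perp}$ has bounded first variation. By Allard's theorem it is rectifiable, so $Q=\nu\otimes\nu$. Taking arbitrarily large $p\perp\nu$ in (8) shows that $U$ and $H$ are normal.

*Proof of (W3)* (compare [MR, ST]). By (W4),

$$\Xi:=-\partial_t\omega-\operatorname{div}(U\omega)\tag{13}$$

is a nonnegative Radon measure on $\mathbb T\times(0,\infty)$. The function $\chi_i$ is locally $BV$ in space-time, and $\varsigma=|\nabla_{x,t}\chi_i|\ll\omega$. So the density $d\omega/d\varsigma$ is positive and finite $\varsigma$-a.e.

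At $\varsigma$-a.e. point $z$, let $T_z$ be the tangent plane of the space-time reduced boundary. By differentiation of measures, $\Xi(B_\rho(z))=O(\rho^d)$. Likewise, the blow-ups of $(U,1)\omega$, normalized by $\rho^{-d}$, converge to a positive multiple of $(U(z),1)\mathcal H^d\llcorner T_z$.

Test (13) with $\rho^{1-d}\varphi((\cdot-z)/\rho)$ and let $\rho\to0$. We get $\int_{T_z}(U(z),1)\cdot\nabla_{x,t}\varphi=0$ for all test functions $\varphi$. Thus $(U(z),1)\in T_z$, which is (W3). ∎

By Fatou's lemma in $t$, the limit also satisfies (W6) provided that, for a.e. $t$ and all continuous $\varphi\ge0$,

$$\limsup_n\int\varphi\,\Delta^n_{ij}\,d\omega^n_t\le C_*\int\varphi\,d(\omega_t-s_{ij}(t)).\tag{14}$$

## 5. Proof of Theorem B

Lemma 5 provides the data. By (5)–(9), Proposition 7 applies with $\omega^\varepsilon_t=e\,dx$ and $\overline m^\varepsilon=\underline m^\varepsilon=m(\bar v)$. Since $\int(\sum_iW(u_i)+g^2)\to0$, each $\chi(t)$ is a partition and $u^\varepsilon(t)\to\chi(t)$.

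Lemma 4 with $\psi=1$ gives $\omega_t\ge s(t)$. At $t=0$ the total masses agree, so (W1) holds.

Next take $\psi=1-c_0|m-m_{ij}|/m_+$. This function equals $1$ on $I_{ij}$ and is at least $1-c_0\ge\frac12$. By (3), Lemma 4 applies with the weights (10). It gives (14), and hence (W6), with $C_*=C_*(\sigma,\mu)$.

It remains to prove positive density. For a.e. $t>0$, Fatou's lemma gives a subsequence along which $\mathbf D(t)$ is bounded. By (6) and (8), the integral hypothesis of Lemma 6 holds along it. Put

$$Z=\{x:u_i\in[\lambda,1-\lambda]\text{ for some }i\}\cup\{|g|\ge\tfrac12\}.$$

We shall use

$$\operatorname{dist}(g,\mathbb Z)\le\sum_iW(u_i)\le C\varepsilon e,\qquad|\nabla g|\le Ce.\tag{15}$$

Outside $Z$ we have $|g|=\operatorname{dist}(g,\mathbb Z)$, so the coupling term is at most $C\sqrt\varepsilon\,e$. Lemmas 2 and 3 then give $\omega^\varepsilon_t(\mathbb T\setminus Z)\le C\lambda+o(1)$.

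We now find the radius required in Lemma 6. If $u_i(x)\in[\lambda,1-\lambda]$, the bound $|\nabla u_i|\le C/\varepsilon$ gives $\omega_t^\varepsilon(B_\varepsilon(x))\ge c_\lambda\varepsilon^{d-1}$.

If $|g(x)|\ge\frac12$, let $A(\rho)$ be the mean of $|g|$ over $B_\rho(x)$. The gradient bound gives $A(\varepsilon)\ge c_1$ for a fixed $c_1\in(0,\frac12)$. Since $\int g^2\le C\sqrt\varepsilon$, we have $A(\varepsilon^{1/(4d)})\to0$ uniformly in $x$. Hence $A(\rho)=c_1$ for some $\rho\in[\varepsilon,\varepsilon^{1/(4d)}]$. By Poincaré's inequality and (15),

$$c_1=\operatorname{dist}(A(\rho),\mathbb Z)\le\frac1{|B_\rho|}\int_{B_\rho(x)}\Big(\big||g|-A(\rho)\big|+\operatorname{dist}(g,\mathbb Z)\Big)\le C\rho^{1-d}\omega^\varepsilon_t(B_\rho(x)).$$

So Lemma 6 applies, and Proposition 7 gives (W2) and (W3). ∎

## 6. Proof of Theorem A

We need a weak-type Poincaré inequality. It is a form of Allard's strong constancy lemma [Al2]; see also [DDG].

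**Lemma 8.** Let $B\subset\mathbb R^d$ be a ball of radius $r$. Let $f,A,Y$ be finite measures on $2B$ with $\nabla f=\operatorname{div}A+Y$. Let $f^a$ be the Lebesgue density of $f$, and let $c$ be the average of $f$ against a standard radial mollifier supported in $\frac12B$. Then

$$|\{\zeta\in B:|f^a(\zeta)-c|>\delta\}|\le C\delta^{-1}\,(|A|+r|Y|)(2B).$$

*Proof.* By scaling and mollification, assume that $B=B_1$ and that the data are smooth on $B_{7/4}$. Let $\epsilon=(|A|+|Y|)(2B)$, and let $\phi$ be the mollifier in the statement. Cut off $A$ and $Y$ outside $B_{3/2}$, and put $f_0=\Delta^{-1}\operatorname{div}(\operatorname{div}A+Y)$.

The Calderón–Zygmund weak $(1,1)$ estimate gives $\|f_0\|_{L^{1,\infty}(B)}\le C\epsilon$. Also $|\phi*f_0|+|\nabla(\phi*f)|\le C\epsilon$ on $B$. Since $f-f_0$ is harmonic in $B_{3/2}$, it equals $\phi*(f-f_0)$ on $B$. Hence $|f-c|\le|f_0|+C\epsilon$ on $B$. ∎

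### Step 1. Restarting

Fix $\eta=2^{-n}$. Start with a solution from Theorem B, and put $X(t)=(\omega_t-s(t))(\mathbb T)$. If $X$ ever exceeds $\eta$, choose $t_1$ with $X(t_1)>\eta$, within $\eta^2$ of the infimum of such times. From $t_1$ on, replace the flow by a solution from Theorem B starting at $\chi(t_1)$. Repeat.

Each restart replaces $\omega_{t_1}$ by the smaller measure $s(t_1)$, so (W1)–(W6) are preserved. It lowers the total mass by more than $\eta$, so there are at most $E(\chi^0)/\eta$ restarts. We obtain weak solutions $(\chi^n,\omega^n,\dots)$, with a common $C_*$, such that

$$\int_0^TX_n\,dt\le2^{-n}\big(T+E(\chi^0)^2\big).\tag{16}$$

Apply Proposition 7 with $w^n=\chi^n$, $Q^n=\nu^n\otimes\nu^n$ and $\kappa^n=0$. For a.e. $t$ we have $X_n(t)\to0$, and $\int|H^n|d\omega^n_t$ is bounded along a subsequence. Lemma 6 applies with $\varepsilon_n=0$ and $Z_n=\bigcup\Sigma^n_{kl}(t)$. So a.e. $\omega_t$ has positive density.

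Lemma 4(b) gives (W1). Moreover, $(1-c_0)\omega^n_t+c_0s^n_{ij}(t)$ dominates the interface measure with weights (10). Lemma 4(b) therefore gives

$$c_0\limsup_n\int\varphi\,d(\omega_t^n-s^n_{ij}(t))\le\int\varphi\,d(\omega_t-s_{ij}(t)).$$

Together with (W6) for $\omega^n$, this implies (14). So the limit is a weak solution.

Define the *drag measure* $b^n=\sum_{i<j}s^n_{ij}/m_{ij}$. By (W6), $\int\Delta^n_{ij}\,ds^n_{ij}(t)\le C_*X_n(t)$. By (2), (16) and the Cauchy–Schwarz inequality, both $b^n-\omega^n/\underline m^n$ and $U^nb^n-H^n\omega^n$ tend to zero in mass on bounded time intervals. Thus

$$b^n\to\omega/\underline m,\qquad U^nb^n\to H\omega.\tag{17}$$

Let $\Xi^n$ be defined as in (13). Its mass is at most $E(\chi^0)$. We may assume $D^n\omega^n+\Xi^n\to\Lambda$, and then $\Xi\le\Lambda$.

### Step 2. Blow-up in space-time

For a.e. $t_0>0$ and $\omega_{t_0}$-a.e. $x_0$, the point $z_0=(x_0,t_0)$ has the following properties, after a rotation.

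- The blow-up of $\omega_{t_0}$ at $x_0$ is $\theta\,\mathcal H^{d-1}\llcorner\{x_d=0\}$, with $0<\theta<\infty$.
- The blow-up of $\chi(t_0)$ is a phase $i$ below this plane and a phase $j$ above it, possibly with $i=j$. This uses $\omega_{t_0}\ge s(t_0)$ and the structure of partitions [AFP, Theorem 4.17].
- The point $z_0$ is an $\omega$-Lebesgue point of $U$, $H$, $1/\underline m$ and $\nu\otimes\nu$, and $\Lambda(B_\rho(z_0))\le C\omega(B_\rho(z_0))$ for small $\rho$.
- The measure $\omega$ has a nonzero tangent measure at $z_0$.

Write $U(z_0)=V\mathbf n$, where $\mathbf n$ is the $d$-th coordinate vector. Put $H_0=H(z_0)$ and $m_0=\underline m(z_0)$. From now on constants may depend on $z_0$.

Dilate space and time about $z_0$ by the same factor $1/\rho$, and multiply measures by $\rho^{-d}$. Call the result $\omega^\rho$. In (11) and (13), $U$ is unchanged, while $H$ and $\Xi$ gain a factor $\rho$.

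Choose $\rho_l\to0$ and $c_l>0$ such that $c_l\omega^{\rho_l}$ has a nonzero limit. For $0\le\varphi\in C^1_c(\mathbb R^d)$, consider

$$t\mapsto c_l\int\varphi(x-Vt\mathbf n)\,d\omega^{\rho_l}_t .$$

By (W4), this is the sum of a monotone function and an absolutely continuous one. By (13) and the choice of $z_0$, the mass of its derivative tends to zero on bounded intervals. So it differs from its value at $t=0$ by $o(1)$, locally uniformly. It follows that $c_l$ has a finite positive limit, and that

$$\omega^{\rho_l}\to\hat\omega:=\theta\,\mathcal H^{d-1}\llcorner\{x_d=Vt\}\,dt .$$

By (W3), $\partial_t\chi+V\partial_d\chi$ tends to zero in mass locally after rescaling. So the rescaled partitions converge to the partition $\hat\chi$ with phase $i$ below the moving plane and phase $j$ above it.

Now take a diagonal sequence of rescaled solutions from Step 1, again indexed by $n$. Write $\nu^n=(\nu',\nu_d)$ with $\nu_d\ge0$. By (16), (17) and $Q^n\omega^n\to\nu\otimes\nu\,\omega$, we can arrange the following, locally in $\mathbb R^d\times\mathbb R$. The measures $|U^n|^2\omega^n$ are bounded,

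$$\omega^n\to\hat\omega,\qquad\chi^n\to\hat\chi,\qquad b^n\to\hat\omega/m_0,\qquad U^nb^n\to H_0\hat\omega,\tag{18}$$

and the error measure

$$\mathcal E^n=\big(|\nu'|+1_{\{|x_d-Vt|\ge1\}}\big)(1+|U^n|)\,\omega^n+|H^n|\omega^n+(\omega^n-s^n)+\Xi^n$$

tends to zero.

### Step 3. The density is the tension of a walk

Write $x=(x',x_d)$ and $\zeta=(x',t)\in\mathbb R^d$. Balls now lie in $\zeta$-space, and we work over $B_{10}$. Put $h=10|V|+2$. Let $\pi$ restrict a measure to $\{|x_d|\le2h\}$ and push it forward to $\zeta$.

For a.e. $\zeta$, the map $x_d\mapsto\chi^n$ has finitely many jumps $y_1<y_2<\cdots$ in $(-h,h)$. They form a walk, whose steps have tensions $\sigma_l$ and mobilities $\mu_l$. For $\psi\in C^1(\mathbb R;[0,1])$ put

$$T_\psi(\zeta)=\sum_l\sigma_l\psi(y_l),\qquad\Psi(x_d)=\psi(x_d)\gamma(|x_d|/h),\qquad f_\psi=\pi(\Psi\omega^n).$$

By slicing, $T_\psi\,d\zeta=\pi(1_{\{|x_d|<h\}}\psi\,\nu_d\,s^n)$. Hence $|f_\psi-T_\psi\,d\zeta|\le C\pi(\psi\mathcal E^n)$.

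Let $U',H'$ be the first $d-1$ components of $U^n,H^n$. Equations (13) and (11) give

$$\begin{aligned}\partial_tf_\psi&=-\operatorname{div}_{x'}\pi(\Psi U'\omega^n)+\pi(\partial_d\Psi\,U^n_d\,\omega^n-\Psi\,\Xi^n),\\ \nabla_{x'}f_\psi&=\operatorname{div}_{x'}\pi(\Psi\,\nu'\otimes\nu'\,\omega^n)+\pi\big((\Psi H'-\partial_d\Psi\,\nu_d\nu')\,\omega^n\big).\end{aligned}$$

Note that $|U'|=|U^n||\nu'|$. Let $B$ be a ball of radius $r$ with $2B\subset B_{10}$, and let $c_{\psi,B}$ be the average of $f_\psi$ from Lemma 8. That lemma yields

$$|\{\zeta\in B:|T_\psi-c_{\psi,B}|>\delta\}|\le\frac C\delta\,\pi\Big(\psi\,\mathcal E^n+r|\psi'|(1+|U^n|)\,\omega^n\Big)(2B).\tag{19}$$

Take $\psi=1$ and $B=B_5$. Since $f_1\to\theta\,d\zeta$, we find that $T_1\to\theta$ in measure. Sums of tensions form a locally finite set. Hence $T_1=\theta$ outside a set of measure $o(1)$.

Outside another set of measure $o(1)$, there is no jump with $|y_l-Vt|\ge1$, and $\chi^n$ is $L^1$-close to $\hat\chi$ on the vertical segment. There the walk runs from $i$ to $j$.

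So the set $G^n\subset B_5$, on which the walk runs from $i$ to $j$ and has tension $\theta$, satisfies $|B_5\setminus G^n|\to0$. This proves part 1.

### Step 4. The motion law on multiple sheets

Assume nonresonance. Then all walks of tension $\theta$ have the same drag $\beta$. Since $\int_{B_5}T_1\to\theta|B_5|$, the measure

$$\epsilon^n=\pi\mathcal E^n+(1+T_1)1_{B_5\setminus G^n}\,d\zeta$$

satisfies $\epsilon^n(B_5)\to0$. On $B_5$ we have

$$\pi\omega^n\le\theta\,d\zeta+C\epsilon^n,\qquad|\pi b^n-\beta\,d\zeta|\le C\epsilon^n.\tag{20}$$

Comparison with (18) gives $m_0=\theta/\beta$.

Consider the drag-weighted height

$$F^n(\zeta)=\sum_l\mu_l^{-1}(y_l-Vt).$$

It tends to zero in $L^1(B_5)$, because $\omega^n$ concentrates on the moving plane. We show that it is Lipschitz on a large set.

Fix $L\ge1$ and let $o_n\to0$ sufficiently slowly. Let $Z^n$ consist of the points $\zeta_0\in G^n\cap B_1$ at which $F^n$ is approximately continuous, $|F^n(\zeta_0)|\le o_n$, and, for all $r\le4$,

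$$\epsilon^n(B_r(\zeta_0))\le o_nr^d,\qquad\pi(|U^n|^2\omega^n)(B_r(\zeta_0))\le L^2r^d .$$

By the maximal inequality, $|B_1\setminus Z^n|\le CL^{-2}+o(1)$. By (20) and $1+|U|\le2L+|U|^2/L$, these balls also satisfy

$$\pi\big((1+|U^n|)\omega^n\big)(B_r(\zeta_0))\le CLr^d.\tag{21}$$

**Claim.** For large $n$, $F^n$ is $CL$-Lipschitz on $Z^n$, with $C$ independent of $L$.

*Proof.* A walk of tension $\theta$ has at most $n_0=\theta/\min\sigma_{kl}$ steps. Fix $\delta>0$ such that distinct sums of tensions in $[0,\theta]$, including the empty sum, differ by more than $8n_0\delta$.

Let $B=B_r(\zeta_0)$ with $\zeta_0\in Z^n$ and $r\le2$. Take a smooth partition of unity $(\psi_k)_{k\in\mathbb Z}$ on $\mathbb R$ such that each $\psi_k$ is supported in an interval of length $2Kr$, at most two are nonzero at any point, and $\sum_k|\psi_k'|\le C/(Kr)$. Set

$$S(B)=\{\zeta\in B\cap G^n:|T_{\psi_k}(\zeta)-c_{\psi_k,B}|\le\delta\text{ for all }k\}.$$

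Summing (19) over $k$ and using (21) gives $|B\setminus S(B)|\le C(o_n+L/K)|B|$. Choose $K$ to be a large fixed multiple of $L$. For large $n$ we then have

$$|B\setminus S(B)|<2^{-d-1}|B|.\tag{22}$$

Take two points of $S(B)$. Split the union of their jump positions into clusters by cutting at every gap larger than $2Kr$. Each cluster has diameter at most $4n_0Kr$.

For a given cluster, add up the functions $\psi_k$ that are nonzero somewhere on it. There are at most $4n_0$ of them. Their sum is $1$ on this cluster and $0$ on the others. So the total tensions that the two walks place in the cluster differ by at most $8n_0\delta$, and are therefore equal. By nonresonance, the two walks also place the same drag in the cluster. Consequently

$$\operatorname{osc}_{S(B)}F^n\le CLr .$$

By (22), $S(B_r(\zeta_0))$ meets $S(B_{r/2}(\zeta_0))$. Summing over dyadic radii and using approximate continuity gives $|F^n-F^n(\zeta_0)|\le CLr$ on $S(B_r(\zeta_0))$. Finally, if $\zeta_0,\zeta_1\in Z^n$ and $r=|\zeta_0-\zeta_1|$, then (22) shows that $S(B_r(\zeta_0))$ meets $S(B_r(\zeta_1))$. This proves the claim. ∎

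Extend $F^n|_{Z^n}$ to a $CL$-Lipschitz function $\tilde F^n$ with $|\tilde F^n|\le o_n$. By the divergence theorem, $\int_{B_1}\partial_t\tilde F^n\to0$. Hence

$$\Big|\int_{Z^n}\partial_t\tilde F^n\,d\zeta\Big|\le CL\,|B_1\setminus Z^n|+o(1)\le\frac CL+o(1).\tag{23}$$

By (W3), the space-time jump set of $\chi^n$ has normal parallel to $(\nu^n,-U^n\cdot\nu^n)$. Its part with $\nu_d>0$ is covered, up to a null set, by countably many $C^1$ graphs over $\zeta$. Their time derivatives equal $U^n\cdot\nu^n/\nu_d$ a.e. on the jump set. By locality of approximate derivatives and slicing, on $Z^n$ we have

$$(\partial_t\tilde F^n+\beta V)\,d\zeta=\pi\big(1_{\{|x_d|<h,\ \nu_d>0\}}(U^n\cdot\nu^n)\,b^n\big).$$

The right side differs from $\pi(U^n_db^n)$ by at most $C\pi\mathcal E^n$. By (20) and the Cauchy–Schwarz inequality,

$$\pi(|U^n|b^n)(B_1\setminus Z^n)\le C/L+o(1).$$

Combining these facts with (23) and (18), we obtain $|\theta H_0\cdot\mathbf n-\beta V|\le C/L$. Let $L\to\infty$. Since $H_0$ is normal, $\beta U=\theta H$ at $z_0$.

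Finally, $\underline m=\theta/\beta$ and (2) give $D\ge\underline m|H|^2=U\cdot H$. So (W4) holds with $U\cdot H$ in place of $D$. This proves part 2. ∎
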